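# A sharp form of Selberg's central limit theorem: Radziwiłł's conjecture and the sign changes of $S(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Radziwiłł's conjecture that the Gaussian asymptotic in Selberg's central limit theorem holds for all upper deviations of size $o(\log\log T)$. We also remove the factors $\log\log\log T$ from the Selberg–Tsang error terms, and show that $S(t)$ changes sign $\asymp T\log T/\sqrt{\log\log T}$ times in $[T,2T]$. All results are unconditional.

## 1. Introduction

Put
$$L=\log T,\qquad \mathcal L=\log\log T,\qquad \Psi(\Delta)=\frac1{\sqrt{2\pi}}\int_\Delta^\infty e^{-u^2/2}\,du .$$
Let $\mathbb P_T$ and $\mathbb E_T$ refer to $t$ uniform in $[T,2T]$. Define $\log\zeta(\frac12+it)$ by horizontal continuation from the right, ignoring ordinates of zeros, and let $S(t)=\pi^{-1}\operatorname{Im}\log\zeta(\frac12+it)$. Selberg's theorem says that for fixed $\Delta$,
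$$\mathbb P_T\Big(\log|\zeta(\tfrac12+it)|>\Delta\sqrt{\mathcal L/2}\Big)\sim\Psi(\Delta),\tag{1}$$
and likewise for $\pi S(t)$.

### Previous results

*Range of validity.* Radziwiłł [R] proved (1) for $\Delta\ll\mathcal L^{1/10-\varepsilon}$ and conjectured that it holds whenever $\Delta=o(\sqrt{\mathcal L})$ [R, Conjecture 1]. He noted that, under the Riemann Hypothesis (RH) and the moment conjectures, no larger range is possible. Inoue [I] and Inoue–Li [IL] obtained Gaussian estimates for $\Delta$ up to order $\mathcal L^{1/6}$, and on RH up to $\mathcal L^{1/6}(\log\mathcal L)^{1/3}$.

Beyond this, estimates were known only up to constant factors. For $\log|\zeta|$ and $\Delta\asymp\sqrt{\mathcal L}$ they are due to Arguin, Bailey, Creighton and Roberts [AB, ABR, AC]. For $S(t)$ and $\Delta\ll\sqrt{\mathcal L}$, Hughes [Hu] found the order of magnitude of the tails and of the probabilities of sufficiently wide fixed windows. He uses RH, citing a proof announced by Alpöge in November 2026.

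*Rate of convergence.* The best known uniform error terms are those of Selberg and Tsang [Ts] (see also [IK]). They are $O((\log\mathcal L)^2/\sqrt{\mathcal L})$ for the modulus and $O(\log\mathcal L/\sqrt{\mathcal L})$ for the argument.

*Sign changes.* Let $\mathcal M(T)$ be the number of sign changes of $S(t)$ in $[T,2T]$. Improving on Selberg [S] and Ghosh, Tsang's thesis [Ts] gives
$$TL\,e^{-C(\log\mathcal L)^2}\ll\mathcal M(T)\ll TL\,\frac{\log\mathcal L}{\sqrt{\mathcal L}} .$$
The expected asymptotic is $TL/\sqrt{\pi\mathcal L}$; see [G, §10].

### New results

**Theorem 1.** Let $|\theta|\le\pi/2$ and $F(t)=\operatorname{Re}\big(e^{-i\theta}\log\zeta(\frac12+it)\big)$. For large $T$ the following hold, with absolute constants.

(a) For all real $\Delta$,
$$\mathbb P_T\big(F>\Delta\sqrt{\mathcal L/2}\big)=\Psi(\Delta)+O\big(\mathcal L^{-1/2}\big).$$

(b) There is $c>0$ such that for $0\le\Delta\le c\sqrt{\mathcal L}$,
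$$\mathbb P_T\big(F>\Delta\sqrt{\mathcal L/2}\big)=\Psi(\Delta)\Big(1+O\Big(\frac{1+\Delta}{\sqrt{\mathcal L}}\Big)\Big).$$

Taking $\theta=0$ proves Radziwiłł's Conjecture 1. Taking $\theta=\pm\pi/2$ gives its analogue for both tails of $S(t)$.

**Theorem 2.** For large $T$,
$$\mathcal M(T)\asymp\frac{T\log T}{\sqrt{\log\log T}} .$$

We do not use RH. To my knowledge, Theorem 1 and the lower bound in Theorem 2 are new even if RH is granted. Given RH, the upper bound in Theorem 2 could also be deduced from Hughes's window estimate. We do not obtain the asymptotic for $\mathcal M(T)$, nor the constant at $\Delta\asymp\sqrt{\mathcal L}$ predicted in [R, Conjecture 2].

### Method

For $\frac12<\sigma<1$, Lamzouri [L] matches the Laplace transform of a short Euler product with that of a random Euler product and applies the saddle-point method. He then passes to $\zeta$ using a zero-density estimate and moments of prime sums.

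On the critical line, the exceptional sets in this last step are too large. We therefore prove the zero-density and moment estimates *under the saddle-point weight*, localized to a unit window of the prime sum. The random Euler product shows that this weight is almost insensitive to ratios $\zeta(s)/\zeta(s+w)$ with $w$ small, and hence to the mollified zeta function. As a result, the indicator $\mathbf 1_{F>V}$ can be approximated by a single short Dirichlet polynomial, with an error the size of the Gaussian *density* at $V$.

Products of truncated exponentials and decomposition by scales come from [RS, Ha]. Related localized weights appear in [ABoR, AB, Hu]. Lemma 4 follows Selberg [S] and Tsang [Ts].

## 2. Set-up

Throughout, $T$ is large. All constants are absolute unless indicated, and $C,c>0$ may change from line to line.

We work in two settings:

- the *arithmetic setting*, where $X(p)=p^{-it}$ and the expectation is $\mathbb E_T$;
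- the *model*, where the $X(p)$ are independent and uniform on the unit circle, with expectation $\mathbb E_X$.

A statement with an unadorned $\mathbb E$ or $\mathbb P$ is asserted in both settings.

Extend $X$ completely multiplicatively to the positive rationals. A *polynomial* is a finite sum $D=\sum_r c_rX(r)$. It is *short* if each $r$ has numerator and denominator at most $T^{1/1000}$. It is *admissible* if the numerators are at most $T^{3/4}$ and the denominators at most $T^{1/100}$.

The frequencies $\log r$ of an admissible polynomial are $T^{-0.76}$-separated. So the Montgomery–Vaughan mean value theorem [MV] gives, for any interval $I$ of length at least $T/2$,
$$\frac1{|I|}\int_I|D|^2\,dt=\big(1+O(T^{-1/5})\big)\,\mathbb E_X|D|^2 .\tag{2}$$
By polarization,
$$\mathbb E_TD=\mathbb E_XD+O\big(T^{-1/5}(\mathbb E_X|D|^2)^{1/2}\big).\tag{3}$$

Let $T_k=T^{4^{-k}}$, and let $J$ be the least integer with $T_J<2$. Then $\sqrt L<2^J<3\sqrt L$. For $j,k\ge20$ put
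$$Y_k=\operatorname{Re}\Big(e^{-i\theta}\sum_{T_{k+1}<p\le T_k}\frac{X(p)}{\sqrt p}\Big),\qquad P_j=\sum_{k\ge j}Y_k,$$
and let $G_j$ be the event that $|Y_k|\le2^k$ for all $k\ge j$. Note that $Y_k=0$ for $k\ge J$. In the arithmetic setting $F$ is as in Theorem 1. **In the model we define $F=P_{20}$.**

Put
$$\ell_k=20\cdot2^k,\qquad E_k(w)=\sum_{0\le n\le\ell_k}\frac{w^n}{n!},\qquad \Pi_j(z)=\prod_{k\ge j}E_k(zY_k).$$
Since $\sum_{k\ge20}\ell_k4^{-k}<1/1000$, the polynomial $\Pi_j(z)$ and its subproducts are short. For $|w|\le\ell_k/10$ we have $|E_k(w)e^{-w}-1|\le e^{-\ell_k}$. Hence
$$|\Pi_j(z)e^{-zP_j}-1|\le\tfrac1{10}\qquad\text{on }G_j,\text{ for }|z|\le2.\tag{4}$$
With no restriction on $Y_k$, we have
$$|E_k(zY_k)-e^{zY_k}|\le|z|\,2^{-\ell_k}e^{4|Y_k|}\qquad(|z|\le2).\tag{5}$$

Hoeffding's lemma states that $\mathbb E_X\exp(\sum Z_p)\le\exp(\frac12\sum\|Z_p\|_\infty^2)$ for independent real variables $Z_p$ of mean zero. Each block of primes has $\sum1/p\ll1$, so $\mathbb E_Xe^{b|Y_k|}\ll_b1$.

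For $|w|\le2$ the Bessel function $I_0$ satisfies $|I_0(w/\sqrt p)-1|<0.6$. Therefore
$$\phi_k(w):=\mathbb E_Xe^{wY_k}=\prod_{T_{k+1}<p\le T_k}I_0\Big(\frac w{\sqrt p}\Big)=\exp\sum_{T_{k+1}<p\le T_k}\Big(\frac{w^2}{4p}+O\Big(\frac{|w|^4}{p^2}\Big)\Big).$$
By Mertens' theorem, for $|w|\le2$ and $20\le j\le J+1$,
$$|\phi_k(w)|\asymp1,\qquad\prod_{k\ge j}\phi_k(w)=\exp\big(w^2\mathcal L/4+O(j|w|^2)\big).\tag{6}$$

## 3. A localized saddle-point weight

For $x\in\mathbb R$, $0\le\nu\le1$ and $20\le j\le J+1$, define
$$\mathcal N_\nu(x)=\mathcal L^{-1/2}e^{-\nu x+\nu^2\mathcal L/4},\qquad R_{j,x,\nu}=\int_{-1/2}^{1/2}e^{-zx}\,\Pi_j(z)\,du\quad\Big(z=\frac\nu2+iu\Big).$$
Then $R_{j,x,\nu}$ is a short polynomial involving only primes $p\le T_j$. By (4), the integrand has real part at least $e^{-1/2}(\cos\frac12-\frac1{10})$ when $G_j$ holds and $|P_j-x|\le1$. Thus
$$|R_{j,x,\nu}|\ge\tfrac13\qquad\text{on }G_j\cap\{|P_j-x|\le1\}.\tag{7}$$

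**Lemma 1.** Let $K\ge1$ and $H=\sum_{p\le T}H_p(X(p))$, where each $H_p$ is a real function of mean zero on the circle with
$$\|H_p\|_\infty\ll\frac{\min(1,K\log p/L)}{\sqrt p}+\frac1p.\tag{8}$$
Then
$$\mathbb E_X\big[|R_{j,x,\nu}|^2e^H\big]\ll e^{Cj}K^C\mathcal N_\nu(x).$$
The constants depend only on the one in (8), which is absolute in every application.

*Proof.* Let $H^{(k)}$ be the part of $H$ from the primes in $(T_{k+1},T_k]$, and let $s_k^2=\sum\|H_p\|_\infty^2$ over those primes. Then
$$s_k\ll\min(1,K4^{-k})+T_{k+1}^{-1/2},\qquad\text{so}\qquad\sum_{k<J}s_k\ll\log2K.$$
By Jensen's inequality and Hoeffding's lemma,
$$\mathbb E_X\big(e^{H^{(k)}}-1\big)^2\le e^{2s_k^2}-1\ll s_k^2.$$

Let $z=\nu/2+iu$, $z'=\nu/2-iu'$ and $w=z+z'$, where $|u|,|u'|\le\frac12$. By (5), Cauchy–Schwarz and $|\phi_k(w)|\asymp1$,
$$\mathbb E_X\big[E_k(zY_k)E_k(z'Y_k)e^{H^{(k)}}\big]=\phi_k(w)\big(1+O(2^{-\ell_k}+s_k)\big).$$
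The primes in $(T_j,T]$ contribute a factor at most $e^{Cj}$, again by Hoeffding's lemma. Expanding $|R_{j,x,\nu}|^2$ and using independence and (6), we get
$$\mathbb E_X\big[|R_{j,x,\nu}|^2e^H\big]\ll e^{Cj}K^Ce^{-\nu x}\int_{-1/2}^{1/2}\int_{-1/2}^{1/2}e^{(\nu^2-(u-u')^2)\mathcal L/4}\,du\,du'.$$
This is $\ll e^{Cj}K^C\mathcal N_\nu(x)$. ∎

## 4. Zero density under the weight

In §§4–5 we fix $20\le j\le J$ and write
$$R=R_{j+1,x,\nu},\qquad\mathcal A=e^{Cj}\mathcal N_\nu(x),\qquad\delta=2^j/L,$$
with $C$ as in Lemma 1.

**Lemma 2.** There is an absolute integer $d$ with the following property. Let $f$ be smooth on $\mathbb R^2$ and supported in $[-1,\frac23]\times[-1,\frac1{20}]$. For $v\in\mathbb R$ put
$$D_{f,v}=\sum_{m,n\ge1}\frac{\mu(n)X(mn)}{(mn)^{1/2+iv}}\,f\Big(\frac{\log m}L,\frac{\log n}L\Big).$$
Then $\mathbb E_T|RD_{f,v}|^2\ll\|f\|_{C^d}^2\,\mathcal A$.

*Proof.* The polynomial $RD_{f,v}$ is admissible, so by (2) we may work in the model. Write $f(\alpha,\beta)=\iint\hat f(\xi,\eta)e^{i(\xi\alpha+\eta\beta)}\,d\xi\,d\eta$. Summing over $m,n$ composed of primes $p\le T$ gives
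$$D_{f,v}=\iint\hat f(\xi,\eta)\prod_{p\le T}\frac{1-X(p)p^{-1/2-iv+i\eta/L}}{1-X(p)p^{-1/2-iv+i\xi/L}}\,d\xi\,d\eta .$$

The function $\varphi\mapsto\log|1-e^{i\varphi}/\sqrt p|$ has mean zero, and both it and its derivative are $O(p^{-1/2})$. So the squared modulus of the product is $e^H$, with $H$ as in Lemma 1 and $K=1+|\xi|+|\eta|$. Minkowski's inequality gives
$$\big(\mathbb E_X|RD_{f,v}|^2\big)^{1/2}\ll\mathcal A^{1/2}\iint|\hat f(\xi,\eta)|\,K^{C/2}\,d\xi\,d\eta .$$
Since $\hat f\ll\|f\|_{C^d}K^{-d}$, any $d>C/2+2$ works. ∎

Fix a smooth function $g$, supported in $[-\frac1{20},\frac1{20}]$ and equal to $1$ on $[0,\frac1{40}]$. Define the mollifier
$$M(s)=\sum_n\mu(n)\,g(\log n/L)\,n^{-s}.$$

**Lemma 3.** Let $1\le u\le L/2$, $|v|\le\sqrt T$ and $s=\frac12+\frac uL+i(t+v)$. Then
$$\mathbb E_T\big[|R|^2\,|\zeta(s)M(s)-1|^2\big]\ll e^{-u/50}\mathcal A .$$

*Proof.* Write $s=\sigma+i\tau$. The approximate functional equation [Iv, Theorem 4.1] states that for $0\le\sigma\le1$, $y_1,y_2\ge1$ and $2\pi y_1y_2=\tau$,
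$$\zeta(s)=\sum_{m\le y_1}m^{-s}+\chi(s)\sum_{m\le y_2}m^{s-1}+O\big(y_1^{-\sigma}+\tau^{1/2-\sigma}y_2^{\sigma-1}\big).$$
Here $|\chi(s)|\asymp\tau^{1/2-\sigma}\asymp e^{-u}$.

Average over $\log y_1/L$ against a fixed smooth probability density, supported in $[\frac25,\frac35]$ and symmetric about $\frac12$. This gives
$$\zeta(s)=\Sigma_1+\chi(s)\Sigma_2(\kappa_t)+O(T^{-1/5}),\qquad\kappa_t=\frac1L\log\frac{\tau}{2\pi T}=O(1/L),$$
where
$$\Sigma_1=\sum_m m^{-s}f_0\Big(\frac{\log m}L\Big),\qquad\Sigma_2(\kappa)=\sum_m m^{s-1}f_0\Big(\frac{\log m}L-\kappa\Big).$$
The fixed smooth function $f_0$ equals $1$ on $[-\frac1{40},\frac25]$. Its values below $-\frac1{40}$ are not used, so we take it to be supported in $[-\frac1{20},\frac35]$.

*The first sum.* Let $\psi$ be smooth, equal to $0$ on $(-\infty,\frac1{80}]$ and to $1$ on $[\frac1{40},\infty)$. By Möbius inversion, the coefficients of $\Sigma_1M(s)-1$ vanish up to $T^{1/40}$. Hence $\Sigma_1M(s)-1=D_{f,v}$ with
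$$f(\alpha,\beta)=f_0(\alpha)g(\beta)\psi(\alpha+\beta)e^{-u(\alpha+\beta)}.$$
Since $\|f\|_{C^d}\ll u^de^{-u/80}$, Lemma 2 bounds this contribution by $O(u^{2d}e^{-u/40}\mathcal A)$.

*The second sum.* For fixed $|\kappa|\le\frac1{40}$ we have $\overline{\Sigma_2(\kappa)}M(s)=D_{f,v}$ with
$$f(\alpha,\beta)=f_0(\alpha-\kappa)g(\beta)e^{u(\alpha-\beta)}.$$
Both $f$ and $\partial_\kappa f$ have $C^d$ norm $O(u^de^{0.7u})$. Also
$$|\Sigma_2(\kappa_t)|^2\ll\int_{-1/40}^{1/40}\big(|\Sigma_2(\kappa)|^2+|\Sigma_2'(\kappa)|^2\big)\,d\kappa .$$
By Lemma 2 and $|\chi(s)|^2\ll e^{-2u}$, this contribution is $O(u^{2d}e^{-0.6u}\mathcal A)$.

*The error term.* Since $M(s)\ll T^{1/40}$, it contributes $O(T^{-7/20}\mathcal A)$.

All three bounds are $O(e^{-u/50}\mathcal A)$. ∎

Let $\mathcal Z$ be the set of $t\in[T,2T]$ such that every nontrivial zero $\rho=\beta+i\gamma$ satisfies
$$|\beta-\tfrac12|\le\delta\qquad\text{or}\qquad|\gamma-t|>\delta\,e^{3|\beta-1/2|/\delta}.$$

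Suppose $t\notin\mathcal Z$. By the symmetry of the zeros, there is a zero $\rho=\frac12+\frac{u_0}L+i(t+v_0)$ with $u_0>2^j$ and $|v_0|\le\delta e^{u_0/200}$. Littlewood's zero-free region $1-\beta\gg\log\log\gamma/\log\gamma$ [Ti, Theorem 5.17] gives $u_0\le L/2-1$.

We have $|\zeta M-1|=1$ at $\rho$. Apply the sub-mean value inequality on the disc of radius $1/L$ about $\rho$. With $s$ as in Lemma 3, it gives
$$1\ll L\int_{2^j-1}^{L/2}\int_{|v|\le2\delta e^{u/200}}|\zeta(s)M(s)-1|^2\,dv\,du .$$
The region of integration does not depend on $t$. So Lemma 3 yields the weighted zero-density estimate
$$\mathbb E_T\big[|R|^2\mathbf 1_{\mathcal Z^c}\big]\ll2^j\mathcal A\int_{2^j-1}^\infty e^{u/200-u/50}\,du\ll e^{-c2^j}\mathcal A.\tag{9}$$

## 5. Comparing $F$ with prime sums

Let $\omega(y)$ be the probability that $1+U_1+U_2>y$, where $U_1,U_2$ are independent and uniform on $[0,1]$. Thus $\omega(y)=1$ for $y\le1$ and $\omega(y)=0$ for $y\ge3$.

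Let $a\ge2$ be an absolute constant, fixed in the next proof. Put $\sigma_1=\frac12+a\delta$, $s_1=\sigma_1+it$, and
$$D_1=\sum_{n\ge2}\frac{\Lambda(n)\omega(\delta\log n)}{n^{s_1}\log n}-\sum_{p\le T_j}\frac1{p^{1/2+it}},\qquad D_2=\delta\sum_n\frac{\Lambda(n)\omega(\delta\log n)}{n^{s_1}}.$$

**Lemma 4.** Let $t\in\mathcal Z$ and $\mathcal E=2^j+|D_2|$. Then there are $O(\mathcal E)$ zeros with $|\gamma-t|\le\delta$, and
$$\log\zeta(\tfrac12+it)=\sum_{p\le T_j}p^{-1/2-it}+D_1-\Xi+O(\mathcal E),$$
where
$$\Xi=\sum_{|\gamma-t|\le\delta}\log^+\frac{\delta}{|\frac12+it-\rho|}\ge0.$$

*Proof.* Write $\rho=\frac12+\delta\eta+i(t+\delta y)$, $r_\rho=\sqrt{a^2+y^2}$ and $N_*=\sum_\rho r_\rho^{-2}$. Since $t\in\mathcal Z$, every zero satisfies
$$|\eta|\le r_\rho/2,\qquad e^{3|\eta|}\le e^3r_\rho .$$
In particular $|s-\rho|\ge\delta r_\rho/2$ for $s=\sigma+it$ with $\sigma\ge\sigma_1$.

Put $\mathcal K(w)=\delta^2e^{w/\delta}(e^{w/\delta}-1)^2w^{-3}$, so that $\frac1{2\pi i}\int_{(2)}n^{-w}\mathcal K(w)\,dw=\omega(\delta\log n)$. Integrating $-\frac{\zeta'}\zeta(s+w)\mathcal K(w)$ and shifting the contour to the left gives Selberg's formula
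$$-\frac{\zeta'}\zeta(s)=\sum_n\frac{\Lambda(n)\omega(\delta\log n)}{n^s}+\sum_\rho\mathcal K(\rho-s)+\sum_{n\ge1}\mathcal K(-2n-s)-\mathcal K(1-s).$$
For $\sigma\ge\sigma_1$, the inequalities above give $\mathcal K(\rho-s)\ll e^{(1/2-\sigma)/\delta}/(\delta r_\rho^2)$. The last two terms are $O(e^{(1/2-\sigma)/\delta})$, since $e^{1/\delta}\le T\le t$. Hence, with a constant independent of $a$,
$$-\frac{\zeta'}\zeta(s)=\sum_n\frac{\Lambda(n)\omega(\delta\log n)}{n^s}+O\Big(e^{(1/2-\sigma)/\delta}\Big(1+\frac{N_*}\delta\Big)\Big).\tag{10}$$

The Hadamard product gives $\sum_\rho\operatorname{Re}(s_1-\rho)^{-1}=\operatorname{Re}\frac{\zeta'}\zeta(s_1)+O(L)$. The terms for $\rho$ and $1-\bar\rho$ add up to
$$\frac{2a(r_\rho^2-\eta^2)}{\delta\big((a-\eta)^2+y^2\big)\big((a+\eta)^2+y^2\big)}\ge\frac{8a}{27\,\delta r_\rho^2}.$$
With (10), this gives $\frac{4a}{27}N_*\le|D_2|+O(2^j+e^{-a}N_*)$. Fix $a$ large enough to absorb the last term. Then $N_*\ll\mathcal E$, which bounds the number of zeros with $|\gamma-t|\le\delta$.

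Now (10) gives $\frac{\zeta'}\zeta(s_1)\ll\mathcal E/\delta$. Integrating (10) over $\sigma\ge\sigma_1$ gives
$$\log\zeta(s_1)=\sum_{p\le T_j}p^{-1/2-it}+D_1+O(\mathcal E).$$

For $\frac12\le\sigma\le\sigma_1$ we have
$$\frac{\zeta'}\zeta(s)=\frac{\zeta'}\zeta(s_1)+\sum_\rho\Big(\frac1{s-\rho}-\frac1{s_1-\rho}\Big)+O(1)=\sum_{|\gamma-t|\le\delta}\frac1{s-\rho}+O\Big(\frac{\mathcal E}\delta\Big).$$
Indeed, a zero with $|y|>1$ contributes $O(1/(\delta r_\rho^2))$, and a zero with $|y|\le1$ has $|s_1-\rho|\asymp\delta$.

Finally, integrate over $[\frac12,\sigma_1]$. For $|y|\le1$ we have $|\frac12+it-\rho|\ll\delta$. So the integral of $1/(s-\rho)$ has real part $\log^+(\delta/|\frac12+it-\rho|)+O(1)$, while its imaginary part is at most $\pi$ in absolute value. ∎

**Proposition 5.** There are absolute constants $B\ge1$ and $c_1>0$ such that, for $20\le j\le J$, the event
$$\mathcal H_j=\big\{|Y_j|\le2^j,\ \ -B4^j\le F-P_j\le B2^j\big\}$$
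satisfies, in both settings,
$$\mathbb E\big[|R_{j+1,x,\nu}|^2\mathbf 1_{\mathcal H_j^c}\big]\ll e^{-c_12^j}\mathcal N_\nu(x).$$

*Proof.* It suffices to prove the bound $O(e^{-c2^j}\mathcal A)$.

*Prime sums.* Put
$$D_3=\sum_{T_{j+1}<p\le T_j}\frac{X(p)}{\sqrt p},\qquad D_4=\sum_{T_j<p\le T_{20}}\frac{X(p)}{\sqrt p}.$$
Let $D$ be one of $D_1,\dots,D_4$, viewed as a polynomial in $X$. The coefficient of $X(p)$ is $O(\delta\log p/\sqrt p)$ for $p\le T_{j+1}$, and is always $O(1/\sqrt p)$. The higher powers of $p$ contribute $O(1/p)$. So for $\epsilon=\pm1\pm i$, the function $\operatorname{Re}(\epsilon D)$ satisfies (8) with $K=4^j$.

Take $l=2^{j-3}$. We have $|D|^{2l}\le(2l)!\sum_\epsilon e^{\operatorname{Re}(\epsilon D)}$, so Lemma 1 gives
$$2^{-2jl}\,\mathbb E_X|RD^l|^2\ll(2l/2^j)^{2l}\,4^{Cj}\mathcal A\ll e^{-c2^j}\mathcal A .$$
Hence in the model
$$\mathbb E_X\big[|R|^2\mathbf 1_{|D|>2^j}\big]\ll e^{-c2^j}\mathcal A.\tag{11}$$
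Taking $D=D_3$ and $D=D_4$ proves the proposition in the model.

For $D=D_1,D_2,D_3$, the power $D^l$ is supported on integers up to $T^{3/8}$, so $RD^l$ is admissible. By (2), the bound (11) then also holds with $\mathbb E_T$.

*Nearby zeros.* In the arithmetic setting, let $\mathcal G$ be the set of $t\in\mathcal Z$ with $|D_1|,|D_2|,|D_3|\le2^j$. By (9) and (11), its complement contributes $O(e^{-c2^j}\mathcal A)$.

Let $\mathcal B$ be the set of $t\in\mathcal G$ lying within $e^{-2^j}/L$ of an ordinate. Partition $[T,2T]$ into intervals $I$ with lengths in $[\frac1{2L},\frac1L]$. If $I$ meets $\mathcal G$, then by Lemma 4 only $O(2^j)$ ordinates lie within $1/L$ of $I$. Thus $|\mathcal B\cap I|\ll2^je^{-2^j}/L$ for every $I$. Also
$$\sup_I|R|^2\ll L\int_I\big(|R|^2+L^{-2}|R'|^2\big)\,dt .$$
The coefficients of $R'=dR/dt$ are at most $L$ times those of $R$ in modulus. Summing over $I$ and using (2), we get
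$$\mathbb E_T\big[|R|^2\mathbf 1_{\mathcal B}\big]\ll2^je^{-2^j}\mathcal A .$$

On $\mathcal G\setminus\mathcal B$ we have $|Y_j|\le2^j$ and $0\le\Xi\ll4^j$, and Lemma 4 gives
$$F-P_j=-\Xi\cos\theta+O(2^j).$$
Since $\cos\theta\ge0$, the event $\mathcal H_j$ holds there if $B$ is large enough. ∎

## 6. A polynomial approximation to the tail event

Fix a smooth function $h$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $0<\lambda\le\frac12$ and real $V$, define the short polynomial
$$Q=\frac1{2\pi}\int h(u)\,e^{-zV}\,\Pi_{20}(z)\,\frac{du}z\qquad(z=\lambda+iu).$$

**Proposition 6.** There is an absolute $c_0>0$ such that for $0<\lambda\le c_0$, $V\le\mathcal L$ and $q\in\{1,2\}$, in both settings,
$$\mathbb E\,|\mathbf 1_{F>V}-Q|^q\ll\mathcal N_{q\lambda}(V).$$

*Proof.* For $20\le m\le J+1$ put
$$W_m=\max_{|z|\le2}\Big|\prod_{20\le k<m}E_k(zY_k)\Big|\ge1,\qquad y=P_m-V .$$

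*Step 1: a pointwise bound.* We claim that
$$|Q-\mathbf 1_{y>0}|\ll W_m\frac{e^{\lambda y}}{1+y^2}\qquad\text{on }G_m.\tag{12}$$
Write $\Pi_{20}(z)=e^{zP_m}\Theta(z)$. The function $\Theta$ is entire and $\Theta(0)=1$. By (4), $|\Theta(z)|\le2W_m$ for $|z|\le2$. We have
$$e^{-\lambda y}Q=\frac1{2\pi}\int h(u)e^{iuy}\frac{du}z+\frac1{2\pi}\int h(u)\frac{\Theta(z)-1}z\,e^{iuy}\,du .$$

By Cauchy's estimates, $(\Theta(z)-1)/z$ and its first two derivatives are $O(W_m)$ for $|z|\le\frac32$. Estimating trivially, or integrating by parts twice, shows that the second term is $O(W_m/(1+y^2))$.

The function $\mathbf 1_{y>0}e^{-\lambda y}$ has Fourier transform $1/z$. The first term is its convolution with a fixed Schwartz function, and so is $O(1)$. For $y\ne0$, Fourier inversion shows that the first term differs from $\mathbf 1_{y>0}e^{-\lambda y}$ by
$$\frac1{2\pi}\int(h(u)-1)e^{iuy}\frac{du}z .$$
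Two integrations by parts show that this is $O(y^{-2})$, uniformly in $\lambda$. This proves (12).

*Step 2: a moment of $W_m$.* By Cauchy's formula, $W_m^4$ is bounded by a constant times the average of $|\prod_{20\le k<m}E_k(zY_k)|^4$ over $|z|=3$. A product of three short polynomials is admissible. So (2), independence and Lemma 1 give
$$\mathbb E\big[|R_{m,x,\nu}|^2W_m^4\big]\ll\mathbb E_X|R_{m,x,\nu}|^2\prod_{20\le k<m}\mathbb E_Xe^{12|Y_k|}\ll e^{Cm}\mathcal N_\nu(x).\tag{13}$$

*Step 3: decomposition by scales.* Let $\Omega_m$ be the event that $m$ is the least integer in $[20,J+1]$ such that $\mathcal H_k$ holds for all $m\le k\le J$. These events partition the space. We have $\Omega_m\subset G_m$, and $\Omega_m\subset\mathcal H_{m-1}^c$ if $m>20$. By Cauchy–Schwarz, (13) and Proposition 5,
$$\mathbb E\big[\mathbf 1_{\Omega_m}W_m^2\,|R_{m,x,\nu}|^2\big]\ll e^{Cm-c_12^m/4}\mathcal N_\nu(x).\tag{14}$$
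For $m=20$ this follows from (13) alone.

Suppose $m\le J$. On $\Omega_m$, the indicators $\mathbf 1_{F>V}$ and $\mathbf 1_{y>0}$ can differ only if $-B2^m\le y\le B4^m$. Together with (12), this shows that on each $\Omega_m$,
$$|\mathbf 1_{F>V}-Q|\ll16^me^{\lambda B2^m}\,W_m\,\frac{e^{\lambda y}}{1+y^2}+\mathbf 1_{m=J+1}.$$

Split according to $n\le y<n+1$ with $n\in\mathbb Z$. Apply (7) and (14) with $x=V+n$ and $\nu=q\lambda$. Since $e^{\nu n}\mathcal N_\nu(V+n)=\mathcal N_\nu(V)$, we obtain
$$\mathbb E|\mathbf 1_{F>V}-Q|^q\ll\mathcal N_{q\lambda}(V)\sum_{m\ge20}e^{Cm+(2\lambda B-c_1/4)2^m}\sum_{n\in\mathbb Z}\frac1{1+n^2}+\mathbb P(\mathcal H_J^c).$$
The sums are $O(1)$ if $\lambda\le c_0:=\min\big(\frac12,\frac{c_1}{16B}\big)$.

Finally, $R_{J+1,0,0}=1$, so Proposition 5 gives $\mathbb P(\mathcal H_J^c)\ll e^{-c_1\sqrt L}$. This is negligible, because $V\le\mathcal L$ implies $\mathcal N_{q\lambda}(V)\ge L^{-1}\mathcal L^{-1/2}$. ∎

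## 7. Proof of Theorem 1

Let $0<\lambda\le c_0$ and $V=\Delta\sqrt{\mathcal L/2}\le\mathcal L$. Proposition 6 in the model, with $q=2$, gives
$$(\mathbb E_X|Q|^2)^{1/2}\ll1+Le^{-\lambda V}\ll L^2\mathcal N_\lambda(V).$$
Hence (3) and Proposition 6 with $q=1$ give
$$\mathbb P_T(F>V)=\mathbb E_XQ+O(\mathcal N_\lambda(V)).$$

By independence, (5) and (6), we have $\mathbb E_X\Pi_{20}(z)=e^{z^2\mathcal L/4}(1+O(|z|))$ for $|z|\le2$. Also $h(u)=1+O(|z|)$ for all real $u$. Therefore
$$\mathbb E_XQ=\frac1{2\pi}\int_{\mathbb R}e^{-zV+z^2\mathcal L/4}\,\frac{du}z+O\Big(\int_{\mathbb R}e^{-\lambda V+(\lambda^2-u^2)\mathcal L/4}\,du\Big).$$
By Laplace inversion, the main term is the probability that a centred Gaussian of variance $\mathcal L/2$ exceeds $V$. We conclude that
$$\mathbb P_T(F>V)=\Psi(\Delta)+O\big(\mathcal L^{-1/2}e^{-\lambda V+\lambda^2\mathcal L/4}\big).\tag{15}$$

This is uniform in $\lambda$, so it also holds for $\lambda=0$. That proves (a) for $V\le\mathcal L$, and larger $V$ follow by monotonicity.

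For (b), let $c=c_0/\sqrt2$ and take the saddle point $\lambda=2V/\mathcal L\le c_0$. The error in (15) is then
$$\ll\mathcal L^{-1/2}e^{-\Delta^2/2}\ll\mathcal L^{-1/2}(1+\Delta)\Psi(\Delta).\qquad∎$$

## 8. Proof of Theorem 2

Take $\theta=\pi/2$, so that $F=\pi S$ in the arithmetic setting. Recall that
$$S(t)=N(t)-1-\vartheta(t)/\pi,$$
where $N(t)$ counts zeros and the Riemann–Siegel function satisfies $\vartheta'(t)\sim L/2$. Thus $S$ jumps upwards at ordinates, and elsewhere decreases with slope $\sim-L/(2\pi)$.

### Upper bound

Each change from positive to negative occurs at a point $t_0$ with $S(t_0)=0$. Such points satisfy $\vartheta(t_0)\in\pi\mathbb Z$, so they are more than $1/L$ apart. For $t\in(t_0-1/L,t_0)$ we have
$$S(t)\le1\qquad\text{and}\qquad S(t+1/L)>-1.$$

Now $S(t)>1$ implies $S(t+1/L)>-1$. So the set of $t\in[T,2T]$ satisfying both displayed inequalities has measure
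$$T\,\mathbb P_T(S>-1)-T\,\mathbb P_T(S>1)+O(1/L).$$
By Theorem 1(a), this is $O(T/\sqrt{\mathcal L})$. Since sign changes alternate in direction, $\mathcal M(T)\ll TL/\sqrt{\mathcal L}$.

### Lower bound

Take $V=0$ and $\lambda=\mathcal L^{-1/2}$. Proposition 6 gives, in both settings,
$$\big(\mathbb E|\mathbf 1_{F>0}-Q|^2\big)^{1/2}\ll\mathcal L^{-1/4}.\tag{16}$$

Let $A>4^{20}$ be a constant to be chosen, let $b=A/L$, and let $T$ be large in terms of $A$. Denote by $*$ the substitution $X(p)\mapsto X(p)p^{-ib}$. It preserves the law of the model, and in the arithmetic setting it is the shift $t\mapsto t+b$.

Let $p_T$ be the proportion of $t\in[T,2T-b]$ with $S(t)S(t+b)<0$, and let $p_X=\mathbb P_X(P_{20}P_{20}^*<0)$. Apply (2) to the short polynomial $Q^*-Q$, and use (16) and the triangle inequality in each setting. This gives
$$\sqrt{p_T}\ge\tfrac12\sqrt{p_X}-C\mathcal L^{-1/4},\tag{17}$$
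with $C$ independent of $A$.

To bound $p_X$ from below, write $-iX(p)p^{-ib/2}=e^{i\varphi_p}$. Then $P_{20}=U-Z$ and $P_{20}^*=U+Z$, where
$$U=\sum_{p\le T_{20}}\frac{\cos(\frac b2\log p)\cos\varphi_p}{\sqrt p},\qquad Z=\sum_{p\le T_{20}}\frac{\sin(\frac b2\log p)\sin\varphi_p}{\sqrt p}.$$
Split $U=U'+U''$ and $Z=Z'+Z''$, where $U'$ and $Z'$ contain the primes $p\le T^{1/A}$.

Negating $\varphi_p$ for all $p>T^{1/A}$ fixes $U$ and $Z'$ and negates $Z''$. Since $\max_\pm|Z'\pm Z''|\ge|Z''|$, it follows that
$$p_X=\mathbb P_X(|U|<|Z|)\ge\tfrac12\,\mathbb P_X\big(|U'+U''|<|Z''|\big).$$

Let $T\to\infty$ with $A$ fixed. By Lindeberg's theorem and Mertens' theorem, $Z''$ converges in law to a centred Gaussian of variance
$$\frac12\int_1^{A4^{-20}}\sin^2(y/2)\,\frac{dy}y=\frac14\log A+O(1).$$
Also $U''$ has mean zero and variance $O(\log A)$. So for $A$ large and $T\ge T_0(A)$, with probability at least $\frac12$ we have both
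$$|Z''|\ge\tfrac14\sqrt{\log A}\qquad\text{and}\qquad|U''|\le\sqrt{\mathcal L}.$$

The variable $U'$ is independent of $(U'',Z'')$ and has variance $\sim\mathcal L/2$. The third absolute moments of its summands add up to $O(1)$. By the Berry–Esseen theorem, its distribution function is within $O(\mathcal L^{-3/2})$ of the corresponding Gaussian one. Conditioning on $(U'',Z'')$ therefore gives
$$p_X\ge c\sqrt{\log A}\,/\sqrt{\mathcal L},$$
with $c>0$ independent of $A$.

Fix $A$ so large that (17) yields $p_T\ge\mathcal L^{-1/2}$. If $S(t)S(t+b)<0$, then $S$ changes sign in $[t,t+b]$. Each sign change accounts for a set of such $t$ of measure at most $b$. Hence
$$\mathcal M(T)\ge\frac{(T-b)\,p_T}{b}\gg\frac{TL}{\sqrt{\mathcal L}}.\qquad∎$$

## References

- [AB] L.-P. Arguin and E. Bailey, *Large deviation estimates of Selberg's central limit theorem and applications*, IMRN (2023); arXiv:2202.06799.
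- [ABR] L.-P. Arguin, E. Bailey and A. Roberts, *Conditional upper bounds for large deviations and moments of the Riemann zeta function*, arXiv:2604.25579.
- [ABoR] L.-P. Arguin, P. Bourgade and M. Radziwiłł, *The Fyodorov–Hiary–Keating conjecture. I*, arXiv:2007.00988.
- [AC] L.-P. Arguin and N. Creighton, *Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line*, arXiv:2603.01711.
- [G] D. A. Goldston, *Notes on pair correlation of zeros and prime numbers*, arXiv:math/0412313.
- [Ha] A. J. Harper, *Sharp conditional bounds for moments of the Riemann zeta function*, arXiv:1305.4618.
- [Hu] S. D. Hughes, *Sharp tails for arguments of Dirichlet $L$-functions*, arXiv:2611.29424.
- [I] S. Inoue, *On the logarithm of the Riemann zeta-function and its iterated integrals*, arXiv:1909.03643.
- [IL] S. Inoue and J. Li, *Joint value distribution of $L$-functions on the critical line*, arXiv preprint (2021).
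- [Iv] A. Ivić, *The Riemann Zeta-Function*, Wiley, 1985.
- [IK] A. Ivić and M. Korolev, *On the distribution of values of the argument of the Riemann zeta-function*, arXiv:1808.10768.
- [L] Y. Lamzouri, *On the distribution of extreme values of zeta and $L$-functions in the strip $1/2<\sigma<1$*, IMRN (2011).
- [MV] H. L. Montgomery and R. C. Vaughan, *Hilbert's inequality*, J. London Math. Soc. (2) 8 (1974), 73–82.
- [R] M. Radziwiłł, *Large deviations in Selberg's central limit theorem*, arXiv:1108.5092.
- [RS] M. Radziwiłł and K. Soundararajan, *Moments and distribution of central $L$-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015).
- [S] A. Selberg, *Contributions to the theory of the Riemann zeta-function*, Arch. Math. Naturvid. 48 (1946), 89–155.
- [Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.
- [Ts] K.-M. Tsang, *The distribution of the values of the Riemann zeta-function*, Ph.D. thesis, Princeton University, 1984.
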